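\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Mab}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\BB}{\mathcal B}
\newcommand{\PP}{\mathbb P}
\newcommand{\reg}{\mathrm{reg}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
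\title{Resolvents, deformations and limits of singular cscK varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a sequence of polarized manifolds has at most one
$\mathbb Q$-Gorenstein klt limit on which the Mabuchi functional has a
minimizer, and that every semistable limit degenerates to this one.
The minimizer is a singular metric of constant scalar curvature.
The dimension, the polarization, and the automorphism group are arbitrary.
We also show that a smoothable variety near such a limit has a minimizer
exactly when it is polystable in a finite-dimensional slice. It follows
that these varieties form a Hausdorff complex analytic moduli space, and
that ordinary K-polystability characterizes the cscK manifolds near it.
\end{abstract}

\begingroup\small\setcounter{tocdepth}{2}\tableofcontents\endgroup

\section{Introduction}

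Two questions come first when moduli spaces are built from canonical
metrics. Which small deformations of a variety with a canonical metric
carry one again? Can a family have two different limits with canonical
metrics? For constant scalar curvature K\"ahler (cscK) metrics, these are
the local part and the separatedness part of the K-moduli conjecture of
Odaka~\cite{Odaka}.

Both questions have been answered for manifolds and for
K\"ahler--Einstein Fano varieties. The first theory perturbs a smooth
metric, and the second relies on Ricci curvature bounds or on the minimal
model program. Limits of manifolds with a general polarization are
usually singular, and they often acquire continuous automorphism groups.
Neither theory applies to them. We answer both questions for such limits
when their singularities are klt.

Our starting point is an idea of H.~Li and B.~Wang~\cite{LW}. They apply
a classical resolvent of the Mabuchi functional to a path of centers and
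obtain a path of metrics with small Calabi energy. They then bound the
Sobolev constant along this path by excluding one of its values.
We use the same two steps to bound the position of a metric in the
Hilbert scheme.

Let $(Y,L)$ be a polarized klt variety of dimension $n\ge2$. Write
$dd^c=\sqrt{-1}\partial\bar\partial$, fix a K\"ahler form
$\omega\in2\pi c_1(L)$, and put
\[
 V=\int_Y\omega^n,\qquad \omega_u=\omega+dd^cu,\qquad
 \MA(u)=V^{-1}\omega_u^n.
\]
A smooth Hermitian metric on $K_Y$ determines a finite measure $\mu$
and a curvature form $\theta=-\Ric(\mu)$. For a smooth closed real
$(1,1)$-form $\gamma$, set
$\bar\gamma=nV^{-1}\int\gamma\wedge\omega^{n-1}$ and
\[
 E(u)=\frac1{(n+1)V}\sum_{k=0}^n\int u\,\omega_u^k\wedge\omega^{n-k},
 \qquad
 \RR_\gamma(u)=\frac1V\sum_{k=0}^{n-1}
 \int u\,\gamma\wedge\omega_u^k\wedge\omega^{n-1-k}-\bar\gamma E(u).
\]
On the space $\EE^1$ of finite-energy potentials, the Mabuchi functional
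and Aubin's functional $I-J$ are
\begin{equation}\label{eq:mabuchi}
 \Mab(u)=\Ent(\MA(u)\mid\mu)+\RR_\theta(u),\qquad
 D(\omega_v,\omega_u)=E(u)-E(v)-\int(u-v)\MA(u).
\end{equation}
Both are unchanged when constants are added to the potentials.

We call $(Y,L)$ a \emph{cscK variety} if $\Mab$ attains its infimum on
$\EE^1$. For smooth $Y$, this means that the class contains a cscK
metric~\cite{BB,CC2}. Singular K\"ahler--Einstein Fano varieties are cscK
varieties~\cite{BBEGZ}, and so is every variety on which $\Mab$ is
coercive modulo automorphisms. In our setting, each minimizer is bounded
and defines a smooth cscK metric on $Y_\reg$; see
Theorem~\ref{thm:minimizers}. We call $(Y,L)$ \emph{semistable} if
$\Mab+\varepsilon D(\omega,\cdot)$ is bounded below for every
$\varepsilon>0$. For the relation between coercivity, uniform
K-stability, and singular cscK metrics on a fixed klt variety, see Fang,
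Han, and Xia~\cite{FHX} and Liu~\cite{Liu}.

\subsection{Uniqueness of limits}

A $\mathbb Q$-Gorenstein smoothing of $(Y,L)$ is a flat polarized
projective family over a smooth pointed curve, with central fibre
$(Y,L)$, smooth remaining fibres, and $\mathbb Q$-Cartier canonical
divisor.

\begin{theorem}[Uniqueness of cscK limits]\label{thm:unique}
Let $\XX\to(C,0)$ and $\XX'\to(C',0')$ be $\mathbb Q$-Gorenstein
smoothings of polarized klt varieties $(Y,L)$ and $(Y',L')$. Suppose that
$\XX_{b_j}$ and $\XX'_{b_j'}$ are isomorphic polarized manifolds for some
sequences $b_j\to0$ and $b_j'\to0'$, and that $(Y,L)$ is a cscK variety.
The following assertions hold for all large $r$.
\begin{enumerate}
\item If $(Y',L')$ is semistable, then $(Y',L'^r)$ has a test
configuration with central fibre $(Y,L^r)$.
\item If $(Y',L')$ is a cscK variety, then $(Y',L'^r)\cong(Y,L^r)$.
\end{enumerate}
\end{theorem}

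No metric or stability hypothesis is imposed on the smooth fibres.
In particular, a fixed polarized manifold has at most one
$\mathbb Q$-Gorenstein degeneration to a klt cscK variety, with the
polarization determined up to a power.

When both limits are smooth, uniqueness is due to Chen and Sun~\cite{CS}
for a fixed manifold and to Dervan and Naumann~\cite{DN} for families.
Their arguments use the stability of the Calabi flow near a smooth cscK
metric. The anticanonical case was proved by C.~Li, X.~Wang, and
Xu~\cite{LWX} and by Spotti, Sun, and Yao~\cite{SSY}, and later
algebraically by Blum and Xu~\cite{BX}. For other polarizations,
Hattori~\cite{Hattori} proved separatedness under special K-stability,
a condition which excludes the polystable case. For surfaces in the
controlled cone, Zhang and Zhou~\cite{ZZ} construct a separated moduli
space of smooth cscK surfaces, and Li, Wang, and Zheng~\cite{LWZ} prove
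uniqueness of the orbifold limit of the Calabi flow.

\subsection{Deformations and the moduli space}

Put $G=\mathrm{SL}(N+1,\mathbb C)$. A reduced, locally closed,
$G$-invariant subscheme $Z$ of a Hilbert scheme of $\PP^N$ is called
\emph{admissible} if its universal family $\XX\to Z$ has three properties.
Each fibre $X_x$ is an $n$-dimensional klt variety embedded by a complete
linear system. Some power of the relative canonical bundle extends from
the smooth locus of $\XX\to Z$ to a line bundle on $\XX$. The points with
smooth fibre are dense in $Z$. We recall in Section~\ref{sec:families}
why every $\mathbb Q$-Gorenstein smoothing is locally induced from an
admissible $Z$.

Let $H\subset G$ be the stabilizer of $y\in Z$. A \emph{slice} at $y$ is
an affine, $H$-invariant, locally closed subvariety $S\subset Z$ through
$y$ such that $G\times_HS\to Z$ is \'etale.

\begin{theorem}[Deformations of a cscK variety]\label{thm:local}
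Let $Z$ be admissible and let $X_y$ be a cscK variety. Then $H$ is
reductive, and there are a slice $S$ and a Euclidean neighborhood $U$ of
$y$ in $S$ such that the following assertions hold for every $x\in U$.
\begin{enumerate}
\item The Mabuchi functional of $X_x$ is bounded below.
\item $X_x$ is a cscK variety if and only if $Hx$ is closed in $S$.
\item A one-parameter subgroup of $H$ degenerates $X_x$ to a cscK variety
in $S$.
\item If $g\in G$ and $gx\in U$, then $g\in H$.
\end{enumerate}
\end{theorem}

For smooth $X_y$, this is the deformation theory of
Sz\'ekelyhidi~\cite{Sz} and Br\"onnle~\cite{Bronnle}, together
with~\cite{CS,DN}. Biquard and Rollin~\cite{BR} smoothed cscK orbifold
surfaces without holomorphic vector fields. The closest earlier result
is that of Pan, T\^o, and Trusiani~\cite{PTT}, who treat klt varieties
on which $\Mab$ is coercive. Under that hypothesis all nearby fibres are
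cscK. When $H$ has positive dimension, this can fail, and
Theorem~\ref{thm:local} identifies the obstruction.

\begin{corollary}[Local Yau--Tian--Donaldson correspondence]\label{cor:ytd}
Let $X_y$ be a cscK variety in an admissible family. A smooth fibre $X_x$
with $x$ near $y$ has a cscK metric in $2\pi c_1(\mathcal O(1))$ if and
only if it is K-polystable.
\end{corollary}

Let $Z^{\mathrm{ss}}$ consist of the points of $Z$ whose orbit closure in
$Z$ contains a cscK variety.

\begin{corollary}[The moduli space]\label{cor:moduli}
For admissible $Z$, the set $Z^{\mathrm{ss}}$ is open in the Euclidean
topology. There are a Hausdorff reduced complex space $\mathfrak M$ and a
$G$-invariant holomorphic surjection $Z^{\mathrm{ss}}\to\mathfrak M$
whose fibres each contain exactly one orbit of cscK varieties. Near the
image of a cscK point $y$, the space $\mathfrak M$ is isomorphic to an
open subset of $S/\!/H$.
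\end{corollary}

This extends the constructions of Fujiki and Schumacher~\cite{FS} and
Dervan and Naumann~\cite{DN} across klt degenerations.

\begin{remark}
We do not assert that $\mathfrak M$ is compact or algebraic, and we do
not treat nonsmoothable varieties. The cscK hypothesis is always the
existence of a minimizer. We do not prove that every cscK metric on
$Y_\reg$ with bounded potential is one.
\end{remark}

\subsection{Outline of the proofs}

On a smooth fibre, let $J_t\chi$ minimize $\Mab+tD(\chi,\cdot)$.
This is a resolvent with center $\chi$ and time step $1/t$. We use the
penalty $D$ where Li and Wang use the squared Mabuchi distance. With this
choice, the potential estimates for small $t$ are independent of the
center, even as the manifold becomes singular.

Fix a cscK point $y$. For $x$ in the slice, we measure how far a metric
on $X_x$ is from the Fubini--Study metrics of the embeddings $hx$,
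$h\in H$, that lie near $y$. Resolvents for which this quantity is
bounded converge, as $x\to y$ and $t\to0$, to a minimizer on a fibre
whose $H$-orbit has $y$ in its closure. Such a fibre must be $X_y$.
Uniqueness of minimizers then excludes one fixed value of the quantity.

The set of all pairs $(t,\chi)$ is connected, so no resolvent with small
$t$ can pass this value. Letting $t$ tend to zero gives
Theorem~\ref{thm:local}. Moving $\chi$ to the Fubini--Study metric of a
second embedding gives Theorem~\ref{thm:unique}. The use of a connected
path in a slice follows~\cite{LWX}, where the path comes from varying a
cone angle.

Section~\ref{sec:families} contains the pluripotential theory in
families. We estimate resolvents in Section~\ref{sec:resolvents} and
study minimizers on the singular fibres in Section~\ref{sec:minimizers}.
Section~\ref{sec:slice} proves the results stated above.

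\medskip
\noindent\textbf{On the usage of AI.} This paper was written by an AI
model and has not been refereed.

\section{Potentials in families}\label{sec:families}

\subsection{Admissible families and energy functionals}

Given a $\mathbb Q$-Gorenstein smoothing, a large power of the
polarization maps a neighborhood of the base point to a Hilbert scheme.
Its image lies in the open set of normal varieties which are embedded by
a complete linear system with no higher cohomology. On this open set, the
condition that a fixed reflexive power of the relative canonical sheaf
be a line bundle is represented by a disjoint union of locally closed
subschemes; see Koll\'ar~\cite[Chapter 3]{Kollar}. The connected group
$G$ preserves each connected component. The klt locus in such a component
is open, by inversion of adjunction. The closure of the smooth fibres in
this locus is an admissible $Z$ that induces the smoothing.

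Fix an admissible $Z$. Let $\omega=dd^c\log|z|^2$ be the Fubini--Study
form. We call a K\"ahler form \emph{ambient} if it is the restriction of
a K\"ahler form on $\PP^N$ cohomologous to $\omega$. A smooth metric on
the relative canonical $\mathbb Q$-line bundle gives $\mu_x$, $\theta_x$,
and $\Mab_x$ on each fibre. We omit $x$ when the fibre is clear. Put
\[
 \rho=\log(\MA(0)/\mu),\qquad\text{so that}\quad
 \Ric(\omega)=-\theta-dd^c\rho\quad\text{on }(X_x)_\reg .
\]

For smooth $\psi$ and $\chi=\omega_\psi>0$, integration by parts gives
\begin{equation}\label{eq:change}
 \RR_{\gamma+dd^c\psi}(u)=\RR_\gamma(u)+\int\psi\,(\MA(u)-\MA(0)),
 \qquad D(\chi,\omega_u)=\RR_\chi(u)-\RR_\chi(\psi).
\end{equation}
On a smooth fibre, the first variation of $D(\chi,\cdot)$ is
$(\tr_{\omega_u}\chi-n)\MA(u)$. This is a difference of two positive
measures of mass $n$. Hence, for every $\chi$,
\begin{equation}\label{eq:lipschitz}
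 |D(\chi,\omega_u)-D(\chi,\omega_v)|\le n\osc(u-v).
\end{equation}

We use the following known results on an individual fibre.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item The functional $I(u,v)=\int(u-v)(\MA(v)-\MA(u))$ satisfies
$I/(n+1)\le D\le I$. It vanishes only when $u-v$ is constant, and it
obeys the triangle inequality up to a dimensional
factor~\cite[Theorem 1.8]{BBEGZ}.
\item The Darvas distance $d_1(u,v)$ is comparable to
$\int|u-v|(\MA(u)+\MA(v))$, with dimensional constants. If
$-\Lambda\omega\le\gamma\le\Lambda\omega$ and
$d_1(u,0),d_1(v,0)\le\Lambda$, then
\[
 |\RR_\gamma(u)-\RR_\gamma(v)|\le C(n,\Lambda)\,d_1(u,v)^{2^{-n}}.
\]
This follows from the mixed Monge--Amp\`ere estimate of Boucksom,
Jonsson, and Trusiani~\cite[Section 1.2]{BJT}.
\item Potentials with zero supremum and entropy at most a given constant
form a $d_1$-compact set~\cite[Theorem 2.17]{BBEGZ}. The functional
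$\Mab$ is $d_1$-lower semicontinuous and convex along psh
geodesics~\cite[Section 4]{PTT}. These are $d_1$-geodesics along which
$E$ is affine.
\item Every $\omega$-psh function on a fibre is the decreasing limit of
restrictions of smooth $\omega$-psh functions on $\PP^N$~\cite{CGZ}.
Multiplying negative approximants by $1-1/k$ makes them strictly
$\omega$-psh.
\item Let $\nu$ be a probability measure such that
$\int e^{-\alpha v}d\nu\le\Lambda$ for all $\omega$-psh $v$ with
$\sup v=0$. If $\MA(u)=f\nu$, $\sup u=0$, and
$\|f\|_{L^p(\nu)}\le\Lambda$ with $p>1$, then
$\|u\|_\infty\le C(n,p,\alpha,\Lambda)$~\cite[Theorem A]{DGG}.
\end{enumerate}

\subsection{Uniform integrability}

Estimates of the next type for families over a disc are due to Di Nezza,
Guedj, and Guenancia~\cite{DGG}; see also~\cite{PTT}. Our sequences do
not lie on a curve, so we give a proof over an arbitrary base.

\begin{lemma}\label{lem:uniform}
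For each compact $\mathcal K\subset Z$, there are $\delta,\alpha,C>0$
such that, on every fibre over $\mathcal K$,
\begin{equation}\label{eq:density}
 \rho\le C,\qquad -C\omega\le\theta\le C\omega,\qquad
 \int e^{-\delta\rho}d\mu\le C,
\end{equation}
and every $\omega$-psh function $v$ with $\sup v=0$ satisfies
\begin{equation}\label{eq:skoda}
 \int e^{-\alpha v}(d\mu+\MA(0))\le C.
\end{equation}
\end{lemma}

\begin{proof}
The bound for $\theta$ follows from smoothness. Locally, express the
$m$th powers of the coordinate $n$-forms as multiples $f_I$ of a generator
of $mK_{\XX/Z}$. Then $e^\rho$ is comparable to $\sum|f_I|^{2/m}$.
Thus $\rho\le C$, and $\Sigma=\{\rho=-\infty\}$ is an algebraic subset
of the singular locus of the fibres.

\paragraph{Step 1.}
We begin with a monomial estimate. Consider a chart of a toroidal
morphism between smooth varieties. The boundary is $z_1\cdots z_k=0$,
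and the morphism is monomial in $z$ and in further invertible
coordinates. Let $\mathsf A$ be the matrix of exponents of
$z_1,\dots,z_k$. Away from the boundary, the fibres are open parts of
cosets of a fixed subgroup of the torus. Suppose that they carry measures
comparable to $\prod|z_i|^{b_i}$ times Haar measure.

Put $s_i=-\log|z_i|$. On one fibre, $\mathsf As$ stays within bounded
distance of a vector $\sigma$. The part where $s$ lies in a unit cube has
bounded Haar measure. The mass of the fibre in the chart is therefore at
most
\[
 C\sum_{s\in\mathbb N^k,\ |\mathsf As-\sigma|\le C}e^{-b\cdot s}.
\]
This is bounded independently of $\sigma$ under the condition
\begin{equation}\label{eq:monomial}
 b_i\ge0\text{ for all }i,\quad
 \text{and the columns of $\mathsf A$ with $b_i=0$ are independent}.
\end{equation}
Indeed, the entries $s_i$ with $b_i>0$ then determine the others up to
boundedly many choices.

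Suppose that the chart lies over $\XX$ and that the measures are the
pullbacks of $\mu_x$. Suppose also that the preimage of $\Sigma$ is a
union of boundary divisors with $b_i>0$. Then $e^{-\rho}$ is bounded by
a negative power of the product of these $|z_i|$. Multiplying by
$e^{-\delta\rho}$ preserves \eqref{eq:monomial} for small $\delta$, and
the last estimate in \eqref{eq:density} follows in the chart.

\paragraph{Step 2.}
Pull the family back to a smooth pointed curve. By inversion of
adjunction~\cite[Theorem 5.50]{KM}, the pair formed by the total space
and its central fibre is plt near that fibre. Take a log resolution on
which the preimage of $\Sigma$ is a divisor. The numbers $b_i$ are twice
the log discrepancies of this pair. They are positive except on the
strict transform of the central fibre, whose column is nonzero.
Step 1 applies. In particular, the masses of $\mu_x$ are bounded along
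the curve, and sets that shrink to $\Sigma$ have mass tending to zero.

\paragraph{Step 3.}
For the general case, we may assume that $Z$ is irreducible.
Abramovich, Denef, and Karu~\cite[Theorem 1.1]{ADK} provide proper
birational maps $\widetilde\XX\to\XX$ and $\widetilde Z\to Z$ from smooth
varieties such that $\widetilde\XX\to\widetilde Z$ is toroidal. The
preimage of $\Sigma$ is a union of boundary divisors, and the complement
of the boundary embeds in $\XX$. A generator of $mK_{\XX/Z}$ pulls back to
a relative logarithmic form whose zeros and poles lie in the boundary.
Thus the measures have the form considered in Step 1.

We check the conditions on $b$ by using curves. For a set $I$ of indices,
consider the arc on which $z_i=c_i\zeta$ for $i\in I$, the other
coordinates being fixed and nonzero. Its image is an algebraic arc in
$Z$, since the charts can be chosen \'etale. A Haar ball of fixed small
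radius in the fibre through the moving point has mass at least
$c|\zeta|^{\sum_Ib_i}$. With $I=\{i\}$, Step 2 gives $b_i\ge0$, with
strict inequality if the divisor maps into $\Sigma$.

Now take $I=\{i:b_i=0\}$. If $\ker\mathsf A$ contained a nonzero vector
supported in $I$, translation in that direction would give at least
$c\log(1/|\zeta|)$ disjoint such balls in one fibre. Each would have mass
at least $c$, contrary to Step 2. This proves \eqref{eq:monomial}.
Finitely many charts give \eqref{eq:density} on a dense set of fibres
near $\mathcal K$, and Fatou's lemma gives it on the others.

\paragraph{Step 4.}
Fix a fibre $Y$. Choose finitely many linear projections to $\PP^n$ with
centers disjoint from $Y$, so that the pullbacks of the Fubini--Study
volume form together dominate $c\omega^n$ on all nearby fibres $X$.
Each projection $p$ is finite on $X$, of fixed degree $d$. After a
uniformly bounded change, $v$ becomes a $p^*\omega_{\PP^n}$-psh function
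$v'\le0$ with $\sup v'\ge-C$.

The maximum of $v'$ over the fibres of $p$ is $\omega_{\PP^n}$-psh, so
its $L^1$ norm is bounded. Over a small ball avoiding the branch locus,
some sheet therefore contains a point where $v\ge-C$. The set $Y_\reg$
is connected, and the family is smooth along it. The submean inequality
along a fixed chain of balls bounds $v$ in $L^1$ on all these sheets.
Thus the trace $p_*v'$ is $d\omega_{\PP^n}$-psh with supremum at least
$-C$. Since $v'\ge(p_*v')\circ p$, uniform exponential integrability on
$\PP^n$ gives \eqref{eq:skoda} for $\MA(0)$. H\"older's inequality and
\eqref{eq:density} give it for $\mu$, with a smaller $\alpha$.
\end{proof}

If $\sup u=0$, then $|\RR_\theta(u)|\le-CE(u)$, and
$-E(u)\le I(u,0)-\int u\MA(0)$. Over a compact subset of $Z$, we obtain
\begin{equation}\label{eq:linear}
 |\RR_\theta(u)|\le C(1+D(\omega,\omega_u)),\qquad
 \Mab(u)\ge-C(1+D(\omega,\omega_u)),\qquad |\Mab(0)|\le C.
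\end{equation}
The first estimate holds for any closed form bounded by a multiple of
$\omega$.

\subsection{Convergence of potentials and embeddings}

Suppose that $x_j\to y$, and write $X_j=X_{x_j}$ and $Y=X_y$. Near a point
of $Y_\reg$ the family is a product. Convergence of functions refers to
these product charts. By \eqref{eq:density}, neither $\mu_{x_j}$ nor
$\omega^n$ concentrates at $Y_{\mathrm{sing}}$. The following lemma is a
simple case of the strong convergence in families introduced
in~\cite{PTT}.

\begin{lemma}\label{lem:convergence}
Assume that the $X_j$ are smooth.
\begin{enumerate}
\item Let $u_j$ be uniformly bounded K\"ahler potentials on $X_j$, with
$\MA(u_j)/\mu_{x_j}$ bounded in $L^2(\mu_{x_j})$. A subsequence converges
in $L^1_{\rm loc}(Y_\reg)$ to a bounded $\omega$-psh function $u$.
Along it, $\MA(u_j)\to\MA(u)$ weakly,
$D(\chi,\omega_{u_j})\to D(\chi,\omega_u)$ for every ambient $\chi$, and
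$\Mab_y(u)\le\liminf\Mab_{x_j}(u_j)$.
\item Let $v\in\EE^1(Y)$ have finite entropy. There are $v^k\to v$ in
$d_1$ with $\Mab_y(v^k)\to\Mab_y(v)$ such that each $v^k$ is a limit as
in \textup{(i)} of a sequence whose Mabuchi energies converge to
$\Mab_y(v^k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Local compactness gives the limit on $Y_\reg$, and it extends to $Y$ by
normality. Choose $w_k\downarrow u$ as in (P4). The Cauchy--Schwarz
inequality and the absence of concentration give
\[
 \limsup_j\int_{X_j}|u_j-w_k|(\MA(u_j)+\MA(w_k))
 \le C\|u-w_k\|_{L^2(\mu_y)}+\int_Y(w_k-u)\MA(w_k).
\]
The last integral is at most $E(w_k)-E(u)$, so the right side tends to
zero. For fixed $k$, the values $\RR_\gamma(w_k)$ on $X_j$ converge to the
value on $Y$. Here $\gamma$ is $\theta$ or any smooth closed form on
$\PP^N$. By (P2), it follows that $\RR_\gamma(u_j)\to\RR_\gamma(u)$.
In view of \eqref{eq:change}, this gives the convergence of $\MA$ and of
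$D$. Relative entropy is jointly lower semicontinuous under weak
convergence, which proves (i).

For (ii), assume $\sup v=0$. Truncation and smoothing give positive
$g_k\in C^\infty(\PP^N)$ such that the probability measures $g_k\mu_y$
converge to $\MA(v)$ in total variation and in entropy. Their potentials
$v^k$ converge to $v$ by (P3), and $\Mab_y(v^k)\to\Mab_y(v)$ by (P2).
On $X_j$, solve the Monge--Amp\`ere equation for the normalization of
$g_k\mu_{x_j}$. By (P5), part (i) applies to the solutions. Their limit
is $v^k$ up to a constant, and their entropies converge because $g_k$ is
continuous and positive.
\end{proof}

An energy bound also controls a change of embedding, provided that both
sequences of images have limits in admissible families.

\begin{lemma}\label{lem:proper}
Let $x_j\to y$ in $Z$, and let $g_j\in G$ satisfy $g_jx_j\to y'$ in an
admissible $Z'$. If $D(\omega,g_j^*\omega)$, computed on $X_{x_j}$, is
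bounded, then $(g_j)$ is bounded in $G$.
\end{lemma}

\begin{proof}
Pass to a subsequence with $a_j=g_j/\|g_j\|\to a\ne0$, and put
$w_j=\log(|a_jz|^2/|z|^2)\le0$. Since $X_y$ spans $\PP^N$, the supremum
of $w_j$ on $X_{x_j}$ is bounded below. By (P1) and \eqref{eq:skoda},
$\int|w_j|\MA(w_j)\le C$. Hence $\{w_j\ge-2C\}$ carries at least half of
$\MA(w_j)$. On a neighborhood of this set in $\PP^N$, the forms
$a_j^*\omega$ converge smoothly to $a^*\omega$. Therefore $(a^*\omega)^n$
has positive mass on $X_y\setminus\PP(\ker a)$, and the image of this set
under $a$ has dimension $n$. The image lies in $X_{y'}$, which is
irreducible and spans $\PP^N$. Thus $a$ is invertible. As
$\det a_j=\|g_j\|^{-N-1}$, the lemma follows.
\end{proof}

\section{Classical resolvents in families}\label{sec:resolvents}

\subsection{The resolvent equation}

Let $X$ be a smooth fibre and let $\chi\in[\omega]$ be any K\"ahler form.
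Set
\[
 t_*(X)=\inf\{t>0:\Mab+tD(\chi,\cdot)\text{ is bounded below}\}.
\]
By \eqref{eq:change}, this number is independent of $\chi$.
For $t>t_*(X)$, the functional is coercive. By Chen and
Cheng~\cite{CC2} and Berman and Berndtsson~\cite{BB}, it has a unique
smooth minimizer $\eta=J_t\chi$, which is the unique solution of
\begin{equation}\label{eq:resolvent}
 \Scal(\eta)+\bar\theta=t(\tr_\eta\chi-n).
\end{equation}
This equation is the continuity path of Chen~\cite{Chen}, and it is one
step of an iteration of Rubinstein~\cite{Rubinstein}. At any solution
with $t>0$, the linearization is invertible modulo
constants~\cite{Chen}. Hence $J_t\chi$ depends continuously on $(t,\chi)$.
Moreover,
\begin{equation}\label{eq:blowup}
 t_*(X)>0\quad\Longrightarrow\quad
 D(\chi,J_t\chi)\to\infty\ \text{ as }t\downarrow t_*(X).
\end{equation}
Otherwise the entropy would be bounded along a sequence. The estimates
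of~\cite{CC1,CC2} would give a solution at $t_*$, and hence at a smaller
parameter. Every solution is a minimizer by convexity, so this
contradicts the definition of $t_*$.

\subsection{A priori estimates}

The two lemmas below adapt the estimates of Chen and
Cheng~\cite{CC1,CC2} to our families. See~\cite{PTT} for the cscK
equation over a disc. Write
\[
 \eta=J_t\chi=\omega_u,\qquad \sup u=0,\qquad \MA(u)=e^F\mu,\qquad
 Q=\tr_\omega\eta,\qquad T=\tr_\eta\omega.
\]

\begin{lemma}\label{lem:c0}
Let $X$ be a smooth fibre over a compact set $\mathcal K$, and suppose
$D(\omega,\eta)\le A$. Consider either of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $t\le\alpha/2$. Write $\chi=\omega_\psi$ with $\sup\psi=0$, and put
$f=t\psi$ and $\beta=t\omega$.
\item $t\chi\le A\omega$. Put $f=0$ and $\beta=t\chi$.
\end{enumerate}
Then $|u|+|F+f|+\|e^F\|_{L^2(\mu)}\le C(\mathcal K,A)$.
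\end{lemma}

\begin{proof}
Put $P=F+f$ and $\mu'=e^{-f}\mu$, so that $\MA(u)=e^P\mu'$.
By \eqref{eq:skoda}, $e^{-f}$ is bounded in $L^2(\mu)$. Thus $\mu'$
satisfies \eqref{eq:skoda} with exponent $\alpha/2$, and its mass is
bounded above and away from zero. It remains to bound $u$ and $P$.

\paragraph{Step 1.}
By \eqref{eq:change}, $u$ minimizes
$\Ent(\MA(\cdot)\mid\mu')+\RR_{\theta+\beta}$. Comparison with $0$ and
\eqref{eq:linear} give $\int P\MA(u)\le C$. Equation
\eqref{eq:resolvent} reads
\begin{equation}\label{eq:P}
 \Delta_\eta P=-\tr_\eta(\theta+\beta)+\bar\theta+nt,
 \qquad\text{so}\quad |\Delta_\eta P|\le\Lambda(1+T).
\end{equation}
Let $\MA(v)=m^{-1}\sqrt{1+P^2}\,\MA(u)$ with $\sup v=0$. The entropy
bound gives $1\le m\le C$. For $0<a\le1$, put $w=P+av-(\Lambda+1)u$.
The arithmetic--geometric mean inequality yields
\begin{equation}\label{eq:w}
 \Delta_\eta w\ge an\,m^{-1/n}(1+P^2)^{1/(2n)}-C.
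\end{equation}

\paragraph{Step 2.}
Choose $\varepsilon,a\in(0,1]$ with $\varepsilon(\Lambda+1)\le\alpha/2$
and $3a\le\alpha/2$. The right side of \eqref{eq:w} is at least $1$ where
$|P|>B$, for a uniform $B$. Since
$\int e^{\varepsilon w}\Delta_\eta w\,\MA(u)\le0$, we obtain
\[
 \int e^{(1+\varepsilon)P+\varepsilon av}d\mu'
 \le\int e^{\varepsilon w}\MA(u)
 \le C\int_{\{|P|\le B\}}e^{\varepsilon w}\MA(u)
 \le C\int e^{-\varepsilon(\Lambda+1)u}d\mu'\le C.
\]
H\"older's inequality and $\int e^{-a(2+\varepsilon)v}d\mu'\le C$ bound
$e^P$ in $L^{1+\varepsilon/2}(\mu')$. By (P5), $u$ and $v$ are bounded.
At a maximum of $w$, \eqref{eq:w} bounds $P$. Hence $P\le C$ everywhere.

\paragraph{Step 3.}
Solve $\MA(v')=\mu'/\mu'(X)$ with $\sup v'=0$. By (P5), $v'$ is bounded.
At a minimum of $P+(\Lambda+1)u-v'$, equation \eqref{eq:P} gives
\[
 0\le C-\tr_\eta\omega_{v'}\le C-ce^{-P/n}.
\]
Thus $P\ge-C$ at that point, and therefore everywhere.
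\end{proof}

\begin{lemma}\label{lem:interior}
Let $x_j\to y$ with $X_{x_j}$ smooth. Let $\chi$ be ambient, let
$t_j\to0$, and suppose that $\eta_j=J_{t_j}\chi$ satisfies
$D(\omega,\eta_j)\le A$. On each compact subset of $(X_y)_\reg$ and for
each $k$, we have $\eta_j\ge C^{-1}\omega$ and $\|u_j\|_{C^k}\le C$ for
all large $j$. The constant is independent of $\chi$.
\end{lemma}

\begin{proof}
The forms $\beta=t_j\chi$ tend to zero smoothly, so
Lemma~\ref{lem:c0}(b) bounds $u$ and $F$. We omit $j$.

\paragraph{Step 1.}
The curvature of $\omega|_X$ has no uniform lower bound. We absorb it in
a weight, as do Guenancia and P\u aun~\cite{GP}. Let $\lambda_i$ be the
eigenvalues of $\eta$ relative to $\omega$. The Aubin--Yau inequality is
\[
 Q\,\Delta_\eta\log Q\ge\Delta_\omega F+\tr_\omega\theta
  +\sum_{i,k}R_{i\bar ik\bar k}\lambda_k/\lambda_i.
\]
The Gauss equation gives $R_{i\bar ik\bar k}\le2$. Hence the sum is at
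least
\[
 -Q\sum_{i,k}(2-R_{i\bar ik\bar k})/\lambda_i
 =-Q\tr_\eta(2n\omega+\theta+dd^c\rho).
\]
Using $Q^{-1}\le T$, we obtain
$\Delta_\eta(\log Q+\rho)\ge Q^{-1}\Delta_\omega F-CT$.

Fix $p\ge2$, put $\nu=\MA(u)$, and define
$w=Qe^{\rho-(p+1)F-\lambda u}$ and $B=-pF-\lambda u$.
By \eqref{eq:P}, a large $\lambda=\lambda(p)$ gives
$\Delta_\eta\log w\ge Q^{-1}\Delta_\omega F+T-C$.
Multiplying by $w^p$ and integrating, we find
\begin{equation}\label{eq:trace}
 p\int w^p|\partial\log w|_\eta^2d\nu+\int Tw^pd\nu
 \le C\int w^pd\nu-\int w^{p-1}e^B\Delta_\omega F\,\MA(0).
\end{equation}
Here we used $wQ^{-1}\nu=e^B\MA(0)$. We have
$-p\Delta_\omega F\le\Delta_\omega B+\lambda Q$. Integrating by parts,
completing the square, and using
$|\partial\log w|_\omega^2\le Q|\partial\log w|_\eta^2$, we get
\[
 \int w^{p-1}e^B\Delta_\omega B\,\MA(0)
 \le\frac{(p-1)^2}4\int w^p|\partial\log w|_\eta^2d\nu.
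\]
The gradient term is absorbed in \eqref{eq:trace}, leaving
$\int Tw^pd\nu\le C\int w^pd\nu$. Since $Q\le e^{F-\rho}T^{n-1}$, we
have $w\le CT^{n-1}$. Thus $\int w^pd\nu\le C_p$. On compact subsets of
the regular locus, $\rho$ is bounded and $T\le CQ^{n-1}$. There $Q$ and
$T$ are bounded in every $L^p$.

\paragraph{Step 2.}
Work in a coordinate ball, with $\eta=dd^c\varphi$ and
$\Gamma=\log\det\varphi_{i\bar k}$. Let $Q$ and $T$ now denote the
Euclidean traces. The function $\Gamma$ is bounded, and
$h=\Delta_\eta\Gamma=\bar\theta+nt-\tr_\eta\beta$. All the following
norms are taken with $\eta$. Since $\Ric(\eta)=-dd^c\Gamma$, the Bochner
formula gives
\[
 e^{-\Gamma/2}\Delta_\eta(e^{\Gamma/2}|\partial\Gamma|^2)
 =|\Gamma_{,ik}+\tfrac12\Gamma_i\Gamma_k|^2+|\Gamma_{i\bar k}|^2
  +2\operatorname{Re}\langle\partial h,\partial\Gamma\rangle
  +\tfrac12h|\partial\Gamma|^2.
\]
With $\Theta=|\varphi_{i\bar kl}|$, we also have
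\[
 |h|\le CT,\qquad|\partial h|\le C(T^{3/2}+T\Theta),\qquad
 \Delta_\eta Q\ge T^{-1}\Theta^2-Q|\Gamma_{i\bar k}|.
\]
Young's inequality shows that $W=e^{\Gamma/2}|\partial\Gamma|^2+Q$
satisfies $\Delta_\eta W\ge-C(T^3+Q)W$.

Let $\zeta$ be a cutoff. Testing $\Delta_\eta\Gamma=h$ with
$\zeta^2\Gamma$ bounds $W$ in $L^1_{\rm loc}$. For $k\ge2$, test the
inequality for $W$ with $\zeta^2W^{k-1}$. Step 1 and H\"older's
inequality give the Euclidean estimate
\[
 \|\nabla(\zeta W^{k/2})\|_{L^b}^2
 \le Ck^2\|\zeta\|_{C^1}^2
       \|W^k\|_{L^\kappa(\operatorname{supp}\zeta)}
\]
for any fixed $1<b<2$ and $\kappa>1$. Choose them so that the Sobolev
conjugate of $b$ exceeds $2\kappa$. Moser iteration and interpolation
down to $L^1$ bound $W$ on a smaller ball. Thus $\eta$ is uniformly
equivalent to the Euclidean metric and $\Gamma$ is uniformly Lipschitz.
The interior estimate of~\cite{TWWY} bounds $\varphi$ in $C^{2,\gamma}$
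for some $\gamma>0$. Schauder estimates for the equations of $\Gamma$ and
$\varphi$ give the higher derivatives.
\end{proof}

\subsection{Limits of resolvents}

\begin{proposition}\label{prop:limit}
Let $x_j\to y$ with $X_{x_j}$ smooth, and suppose that
$\eta_j=J_{t_j}\chi_j$ has $D(\omega,\eta_j)$ bounded. Assume either that
$t_j\to0$, or that $\chi_j=\chi$ is a fixed ambient form and $t_j\to t$.
Then a subsequence of the potentials converges as in
Lemma~\ref{lem:convergence}\textup{(i)}. The limit minimizes $\Mab_y$ in
the first case and $\Mab_y+tD(\chi,\cdot)$ in the second.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:c0} verifies the hypotheses of
Lemma~\ref{lem:convergence}(i). Let $v_j$ be a uniformly bounded sequence
converging to one of the potentials $v^k$ in
Lemma~\ref{lem:convergence}(ii). Minimality gives
\[
 \Mab_{x_j}(u_j)\le\Mab_{x_j}(v_j)
   +t_j\bigl(D(\chi_j,\omega_{v_j})-D(\chi_j,\omega_{u_j})\bigr).
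\]
In the first case, the last term tends to zero by \eqref{eq:lipschitz},
whatever the centers are. In the second case, it converges by
Lemma~\ref{lem:convergence}(i). Let $j\to\infty$ and then $k\to\infty$.
\end{proof}

The next lemma supplies the initial point of each continuity argument.

\begin{lemma}\label{lem:start}
Let $X_y$ be semistable, let $\chi$ be ambient, and fix $t>0$. If
$x_j\to y$ with $X_{x_j}$ smooth, then $t_*(X_{x_j})<t$ for large $j$,
and $D(\chi,J_t\chi)$ is bounded along this sequence. If $u_*$ minimizes
$\Mab_y$, then
\[
 \limsup_jD(\chi,J_t\chi)\le D(\chi,\omega_{u_*}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:linear}, there is $t_1>t$ such that
$\Mab+t_1D(\chi,\cdot)\ge D(\chi,\cdot)-C$ on all $X_{x_j}$. Hence
$D(\chi,J_{t_1}\chi)\le A_0$. By semistability, we may increase $A_0$ so
that every minimizer of $\Mab_y+sD(\chi,\cdot)$ with $s\ge t$ has
$D(\chi,\cdot)\le A_0$.

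Decrease the parameter from $t_1$ to $t$. If the value $A_0+1$ were
reached for infinitely many $j$, Proposition~\ref{prop:limit} would give
such a minimizer with $D(\chi,\cdot)=A_0+1$. Thus this value is not
reached for large $j$, and \eqref{eq:blowup} gives $t_*<t$.
Finally, every limit $u$ at the parameter $t$ satisfies
\[
 \Mab_y(u)+tD(\chi,\omega_u)\le\Mab_y(u_*)+tD(\chi,\omega_{u_*})
 \le\Mab_y(u)+tD(\chi,\omega_{u_*}).\qedhere
\]
\end{proof}

\section{Minimizers on a smoothable variety}\label{sec:minimizers}

We need the following properties on every fibre of $Z$, so we include
proofs. They follow the smooth and Fano models. Regularity is obtained by
penalization, as in Berman, Darvas, and Lu~\cite{BDL} and Chen and
Cheng~\cite{CC2}. Uniqueness and reductivity follow the scheme of
Berndtsson~\cite{Berndtsson} and~\cite{BBEGZ}. The last part is the
argument of Darvas and Rubinstein~\cite{DR}.

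\begin{theorem}\label{thm:minimizers}
Let $Y=X_y$ be a cscK variety, with stabilizer $H\subset G$.
\begin{enumerate}
\item Every minimizer $u$ with $\sup u=0$ is bounded, has bounded
$F=\log(\MA(u)/\mu)$, and defines a smooth cscK metric on $Y_\reg$.
These bounds, and the interior bounds of Lemma~\ref{lem:interior}, depend
on $u$ only through an upper bound for $D(\omega,\omega_u)$.
\item The group $H$ is reductive. It preserves $\Mab$ and acts
transitively on the minimizing metrics.
\item For each $A$ there is $C$ such that $\Mab(v)\le A$ implies
$D(\omega,h^*\omega_v)\le C$ for some $h\in H$.
\end{enumerate}
\end{theorem}

\begin{proof}
Pullback by $h\in H$ changes $\Mab$ by a constant. This constant is zero
because the infimum is finite.

\paragraph{Step 1.}
Let $u$ be a minimizer. By (P4), there are ambient forms $\chi_k$ with
$\varepsilon_k=D(\chi_k,\omega_u)\to0$. Fix $k$. Lemma~\ref{lem:start}
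and a diagonal choice give smooth fibres $X_{x_j}\to Y$ and $t_j\to0$
with $\limsup_jD(\chi_k,J_{t_j}\chi_k)\le\varepsilon_k$. By (P1), the
upper limit of $D(\omega,J_{t_j}\chi_k)$ is at most
$C_n(D(\omega,\omega_u)+\varepsilon_k)$. Lemmas~\ref{lem:c0}
and~\ref{lem:interior} give a limit $u_k$ which is cscK on $Y_\reg$ and
satisfies all the bounds in (i), uniformly in $k$. Also
$D(\chi_k,\omega_{u_k})\le\varepsilon_k$, so $I(u_k,u)\to0$.
By (P1) and (P3), $u_k\to u$ up to constants. This proves (i).

\paragraph{Step 2.}
Let $u_s$, $0\le s\le1$, be the psh geodesic between two minimizers.
It is bounded and Lipschitz in $s$, since its endpoints are bounded.
By (P3), it consists of minimizers, and the estimates in (i) are uniform
in $s$.

Subtract the cscK equations at two times. The difference quotient is a
bounded solution of a linear fourth-order elliptic equation on $Y_\reg$,
whose ellipticity and coefficients are locally controlled in every
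$C^k$. Thus $s\mapsto u_s$ is Lipschitz with values in $C^k_{\rm loc}$.
Mollify in $s$ and pass to the limit in the Monge--Amp\`ere operator.
The spatial Hessians converge uniformly, and the mixed derivatives
converge boundedly almost everywhere. The geodesic equation therefore
becomes
\begin{equation}\label{eq:geodesic}
 \ddot u=|\partial\dot u|^2_{\omega_{u_s}}.
\end{equation}
Repeated differentiation shows that $u$ is smooth on $Y_\reg\times(0,1)$.

\paragraph{Step 3.}
Put $s=\tau+\bar\tau$ with $\tau\in\mathbb C/\sqrt{-1}\mathbb Z$. On the
product, let $\Omega=\omega+dd^cu$, so that $\Omega\ge0$ and
$\Omega^{n+1}=0$. Its kernel is spanned by $\partial_\tau-\xi$, where
$\xi$ is the $(1,0)$-gradient of $\dot u$ for $\omega_{u_s}$.
The curvature identity for the Monge--Amp\`ere foliation, as in Chen and
Tian~\cite{CT}, reads
\begin{equation}\label{eq:foliation}
 (\theta+dd^cF)\wedge\Omega^n
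 =|\bar\partial_Y\xi|^2\,\omega_{u_s}^n\wedge
   \sqrt{-1}\,d\tau\wedge d\bar\tau .
\end{equation}
Let $\zeta(s)\ge0$ be smooth with compact support in $(0,1)$. Both $\Mab$
and $E$ are affine in $s$. Pairing \eqref{eq:mabuchi} with $\zeta''$ and
integrating the energy term by parts, we get
\begin{equation}\label{eq:second}
 \int(F\,dd^c\zeta+\zeta\theta)\wedge\Omega^n=0.
\end{equation}

To integrate the first term by parts near the singularities, choose $C$
with $\theta\le C\omega$ and put $B=F-Cu$. This function is bounded, and
\eqref{eq:foliation} gives
\[
 dd^cB\wedge\Omega^n=(dd^cF+C\omega)\wedge\Omega^n\ge0.
\]
Let $\sigma\le0$ be $\omega$-psh, smooth on $Y_\reg$, and tending to
$-\infty$ along $Y_{\rm sing}$. Then $dd^c(\sigma-u)\wedge\Omega^n\ge0$.
Let $B_\varepsilon$ be a regularized maximum of
$B+\varepsilon(\sigma-u)$ and the constant $-\sup|B|-2$.
It satisfies $dd^cB_\varepsilon\wedge\Omega^n\ge0$ and is constant near
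the singular set. Since $\int dd^c\zeta\wedge\Omega^n=0$, Stokes' theorem
gives
$\int B_\varepsilon\,dd^c\zeta\wedge\Omega^n
=\int\zeta\,dd^cB_\varepsilon\wedge\Omega^n$.
By dominated convergence and Fatou's lemma,
\[
 \int B\,dd^c\zeta\wedge\Omega^n
 \ge\int\zeta\,(dd^cF+C\omega)\wedge\Omega^n,
\]
where the last integral is over the regular locus. As $u$ is bounded,
$\int u\,dd^c\zeta\wedge\Omega^n=-\int\zeta\,\omega\wedge\Omega^n$.
Combining these facts with \eqref{eq:second}, we obtain
$\int\zeta(\theta+dd^cF)\wedge\Omega^n\le0$. By \eqref{eq:foliation},
$\xi$ is holomorphic on $Y_\reg$ at every time.

\paragraph{Step 4.}
Let $\varphi_s$ be the local weight of the metric on $\mathcal O(1)$
defined by $u_s$. Then $a=\dot\varphi-\xi(\varphi)$ is holomorphic.
Equation \eqref{eq:geodesic} says that $\ddot\varphi=\xi(\dot\varphi)$.
Applying $\bar\partial_Y$ gives $\dot\xi=0$, and then $\dot a=0$.
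If $w$ is the fibre coordinate of $\mathcal O(-1)$, the field
$\mathsf v=\xi+aw\partial_w$ is globally defined on the cone over
$Y_\reg$. It sends linear forms to sections of $\mathcal O(1)$ on
$Y_\reg$. These are again linear forms, because $Y$ is normal and the
linear system is complete. Thus $\mathsf v$ is a linear vector field, and
its flow preserves $Y$.

On the cone, $\Psi_s=\log|z|^2+u_s$ satisfies
$\dot\Psi=\mathsf v(\Psi)$. Hence
$\Psi_{\tau+\bar\tau}=\Psi_0\circ e^{\tau\mathsf v}$. After removing the
trace of $\mathsf v$, we have $e^{\tau\mathsf v}\in H$ and
$\omega_{u_1}=(e^{\mathsf v/2})^*\omega_{u_0}$. This proves transitivity.
For imaginary $\tau$, the flow lies in the stabilizer $K\subset H$ of
$\omega_{u_0}$. This closed subgroup is compact by (P1) and
Lemma~\ref{lem:proper}. Taking $\omega_{u_1}=h^*\omega_{u_0}$, we find
that every $h\in H$ lies in $K\exp(\sqrt{-1}\operatorname{Lie}K)$.
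Thus $K$ is Zariski dense in $H$, which proves (ii).

\paragraph{Step 5.}
Normalize potentials by $E=0$, so that $H$ acts by $d_1$-isometries.
Fix a minimizer $u_0$. If (iii) fails, there are $v_k$ with
$\Mab(v_k)\le A$ whose distance from the orbit of $u_0$ tends to
infinity. We may assume that $d_1(v_k,u_0)$ is within $1/2$ of this
distance. Let $w_k$ be the point at distance $1$ from $u_0$ on the
geodesic to $v_k$. Its distance from the orbit is at least $1/2$.
Convexity gives $\Mab(w_k)\to\Mab(u_0)$. By (P3), a subsequence converges
to a minimizer, contrary to (ii).
\end{proof}

\section{Resolvents near a cscK variety}\label{sec:slice}

Throughout this section, $Y=X_y$ is a cscK variety with stabilizer $H$,
and $\eta_Y$ is a fixed minimizing metric.

\subsection{The slice}

Embed the Hilbert scheme equivariantly in some $\PP(\mathbb W)$, and let
$\hat y\in\mathbb W$ lie over $y$. Since $H$ is reductive, the subspace
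$\mathbb C\hat y+\operatorname{Lie}(G)\hat y$ has an $H$-invariant
complement $\mathbb W'$. The points $[\hat y+w]$, $w\in\mathbb W'$, form a
linear representation of $H$ with origin $y$, transverse to $Gy$.
Intersect it with the closure of $Z$. Any closed $H$-invariant subset not
containing $y$ can be removed by inverting an invariant function.
Removing the complement of $Z$ and the non-\'etale locus, we obtain a
slice $S$.

Let $q:S\to S/\!/H$ be the affine quotient. Each fibre of $q$ contains
exactly one closed orbit, which lies in the closure of every orbit in
that fibre. Since $G\times_HS\to Z$ is \'etale, the smooth fibres are
dense in $S$, and the stabilizers of a point of $S$ in $H$ and in $G$ have
the same dimension.

For $g\in G$, the difference $c(g,x)=\Mab_x(g^*\eta)-\Mab_{gx}(\eta)$ is
independent of the metric $\eta$ on $X_{gx}$. In fact, if
$g^*\omega=\omega_w$ and $g^*\mu_{gx}=e^f\mu_x$, then \eqref{eq:change}
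gives
\begin{equation}\label{eq:cocycle}
 c(g,x)=\RR_\theta(w)+\int f\MA(w).
\end{equation}

\begin{lemma}\label{lem:cm}
After shrinking $S$ as above, there is a continuous function $\Phi$ on
$S$ such that $c(h,x)=\Phi(x)-\Phi(hx)$ for $h\in H$ and $x\in S$.
\end{lemma}

\begin{proof}
Put $\mathcal L=\mathcal O(1)$ and consider the combination of Deligne
pairings
\[
 \Lambda=\langle K_{\XX/Z},\mathcal L,\dots,\mathcal L\rangle
  -\tfrac{\bar\theta}{n+1}\langle\mathcal L,\dots,\mathcal L\rangle .
\]
This $G$-linearized $\mathbb Q$-line bundle is a multiple of the CM line
bundle; see Phong, Ross, and Sturm~\cite{PRS}. Our smooth metrics induce
a metric on $\Lambda$, which is continuous by Moriwaki~\cite{Moriwaki}.
Formula \eqref{eq:cocycle} is the change-of-metric formula for these
pairings. Thus $c(g,x)$ is a fixed nonzero multiple of the logarithm of
the norm of $g:\Lambda_x\to\Lambda_{gx}$.

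By Theorem~\ref{thm:minimizers}, $c(h,y)=0$ for $h\in H$. The algebraic
character of $H$ on $\Lambda_y$ has modulus one, so it has finite order.
By reductivity, a power of $\Lambda$ has an $H$-invariant section on $S$
which is nonzero at $y$. Remove its zero set, and let $\Phi$ be the
appropriate multiple of the logarithm of its norm.
\end{proof}

\begin{lemma}\label{lem:closed}
If $z\in S$ and $X_z$ is a cscK variety, then $Hz$ is closed in $S$.
\end{lemma}

\begin{proof}
Let $h_kz\to z_0\in S$. By Lemma~\ref{lem:cm} and \eqref{eq:linear},
$\Mab_z(h_k^*\omega)=\Mab_{h_kz}(\omega)+c(h_k,z)$ is bounded.
Apply Theorem~\ref{thm:minimizers}(iii) to $X_z$. It gives $g_k\in G$
fixing $z$ such that $D(\omega,(h_kg_k)^*\omega)$ is bounded.
By Lemma~\ref{lem:proper}, the sequence $h_kg_k$ is bounded, so
$z_0\in Gz$. The orbits $Hz_0$ and $Hz$ therefore have the same
dimension. Orbits in the boundary of $Hz$ have smaller dimension, and
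hence $z_0\in Hz$.
\end{proof}

\subsection{An excluded level}

Fix a compact neighborhood $\BB$ of $y$ in $S$. For $x\in\BB$ with $X_x$
smooth and a K\"ahler metric $\eta\in[\omega]$ on $X_x$, define
\[
 \ell_x(\eta)=\inf\{D(h^*\omega,\eta):h\in H,\ hx\in\BB\},
 \qquad R=D(\omega,\eta_Y)+1.
\]
By \eqref{eq:lipschitz}, $\ell_x$ is continuous in the uniform topology
on potentials. It plays the role that the Sobolev constant plays
in~\cite{LW}.

\begin{theorem}\label{thm:level}
There are $t_0>0$ and a neighborhood $U\subset\BB$ of $y$ such that
$\ell_x(J_t\chi)\ne R$ whenever $x\in U$, $X_x$ is smooth,
$t_*(X_x)<t\le t_0$, and $\chi\in[\omega]$ is a K\"ahler form on $X_x$.
\end{theorem}

\begin{proof}
Otherwise there are $x_j\to y$, $t_j\to0$, and $\eta_j=J_{t_j}\chi_j$
with $\ell_{x_j}(\eta_j)=R$. Choose $h_j\in H$ with $h_jx_j\in\BB$ and
$D(h_j^*\omega,\eta_j)\le R+1$. We may assume $h_jx_j\to z\in\BB$.
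The metrics $(h_j)_*\eta_j$ are resolvents on $X_{h_jx_j}$.
By Proposition~\ref{prop:limit}, a subsequence converges to a minimizing
metric $\eta$ on $X_z$.

Lemma~\ref{lem:closed} shows that $Hz$ is closed. Since
$q(z)=\lim q(x_j)=q(y)$ and $y$ is fixed by $H$, we have $z=y$.
By Theorem~\ref{thm:minimizers}, $\eta=h^*\eta_Y$ for some $h\in H$.
Then $hh_jx_j\to y$, so these points eventually lie in $\BB$.
The form $h^*\omega$ is ambient. Therefore
\[
 R=\ell_{x_j}(\eta_j)\le D\bigl(h^*\omega,(h_j)_*\eta_j\bigr)
 \longrightarrow D(h^*\omega,h^*\eta_Y)=R-1,
\]
which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:trapped}
After shrinking $U$, there is $C$ such that every smooth fibre $X_x$,
$x\in U$, satisfies $\Mab_x\ge-C$ and
\begin{equation}\label{eq:trapped}
 \ell_x(J_t\chi)<R\qquad
 \text{for all $0<t\le t_0$ and all K\"ahler forms $\chi\in[\omega]$}.
\end{equation}
\end{proposition}

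\begin{proof}
By Lemma~\ref{lem:start}, we may shrink $U$ so that $t_*(X_x)<t_0$ and
$\ell_x(J_{t_0}\omega)\le D(\omega,J_{t_0}\omega)<R$.
Given $t\in(t_*,t_0]$ and $\chi$, join $(t_0,\omega)$ to $(t,\chi)$ by a
segment. The resolvents form a continuous path on which $\ell_x$ never
equals $R$. This proves \eqref{eq:trapped} for $t>t_*$.

In particular, $D(h^*\omega,J_t\omega)<R$ for some $h\in H$ with
$hx\in\BB$. Lemma~\ref{lem:cm} and \eqref{eq:linear} give
\[
 \Mab_x(J_t\omega)=\Mab_{hx}(h_*J_t\omega)+c(h,x)\ge-C.
\]
Minimality then gives $tD(\omega,J_t\omega)\le C$, so $t_*=0$ by
\eqref{eq:blowup}. It also gives $\Mab_x+tD(\omega,\cdot)\ge-C$.
Let $t\to0$.
\end{proof}

\subsection{Proofs of the main results}

We first choose the center in \eqref{eq:trapped} to come from a second
embedding.

\begin{proposition}\label{prop:two}
Let $x_j\to y$ in $S$ with $X_{x_j}$ smooth. Suppose that $g_jx_j\to y'$
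in an admissible $Z'$ and that $X_{y'}$ is semistable. Along a
subsequence, we can write $g_j=k_jh_j$ with
\[
 h_j\in H,\qquad k_j\to k\in G,\qquad h_jx_j\to z\in q^{-1}(q(y)).
\]
In particular $y'=kz$. If $X_{y'}$ is a cscK variety, then $z=y$.
\end{proposition}

\begin{proof}
On $X_{x_j}$, put $\eta_j=J_{t_0}(g_j^*\omega)$. Lemma~\ref{lem:start},
applied at $y'$, bounds $D(g_j^*\omega,\eta_j)$. By \eqref{eq:trapped},
there are $h_j\in H$ with $h_jx_j\in\BB$ and $D(h_j^*\omega,\eta_j)<R$.
Thus $D(h_j^*\omega,g_j^*\omega)$ is bounded, by (P1). Pass to a
subsequence with $h_jx_j\to z$. Then $q(z)=q(y)$, and
Lemma~\ref{lem:proper} shows that $k_j=g_jh_j^{-1}$ is bounded.
The last assertion follows from Lemma~\ref{lem:closed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
For large $r$, the $r$th powers of the polarizations induce the two
smoothings from admissible subschemes $Z$ and $Z'$ of the same Hilbert
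scheme. The isomorphic fibres give $x_j\to y$ and $g_jx_j\to y'$.
Moving $x_j$ by elements of $G$ that tend to the identity, we may assume
$x_j\in S$. Proposition~\ref{prop:two} gives $y'\in Gz$, with $y$ in the
closure of $Hz$. By the Hilbert--Mumford criterion~\cite{Kempf}, a
one-parameter subgroup of $H$ takes $z$ to $y$ in the limit. This is the
test configuration in (i). Under the hypothesis of (ii), we have $z=y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Reductivity was proved in Theorem~\ref{thm:minimizers}. Take $U$ open as
in Proposition~\ref{prop:trapped}, and fix $x\in U$.

\paragraph{Step 1.}
Choose $x_j\to x$ in $U$ with smooth fibres. The bound
$\Mab_{x_j}\ge-C$ and Lemma~\ref{lem:convergence}(ii) give (i).
Next choose $t_j\to0$. By \eqref{eq:trapped}, there are $h_j\in H$ with
$h_jx_j\in\BB$ and $D(h_j^*\omega,J_{t_j}\omega)<R$. Along a subsequence,
$h_jx_j\to z$ with $q(z)=q(x)$. Proposition~\ref{prop:limit} shows that
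$X_z$ is a cscK variety. By Lemma~\ref{lem:closed}, $Hz$ is the closed
orbit in the closure of $Hx$. The Hilbert--Mumford criterion gives (iii).
If $Hx$ is closed, then $Hx=Hz$. Together with Lemma~\ref{lem:closed},
this proves (ii).

\paragraph{Step 2.}
If (iv) fails for every smaller $U$, there are $g_j\notin H$ and
sequences $x_j\to y$ and $x_j'=g_jx_j\to y$ in $S$. We may assume that
the fibres are smooth. Indeed, perturb $x_j$ in $S$, and multiply $g_j$
by an element close to the identity to return its image to $S$.
The condition $g_j\notin H$ persists because $H$ is closed.

Proposition~\ref{prop:two} gives $g_j=k_jh_j$ with $h_jx_j\to y$ and
$k_j\to k\in H$. The points $[k_j,h_jx_j]$ and $[1,x_j']$ of
$G\times_HS$ converge to $[1,y]$ and have the same image in $Z$.
An \'etale map is locally injective, so they agree for large $j$.
Then $k_j\in H$, contrary to $g_j\notin H$.
\end{proof}

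\begin{proof}[Proof of Corollary~\ref{cor:ytd}]
We may assume $x\in U$. Theorem~\ref{thm:local}(iii) gives a test
configuration of $X_x$ whose central fibre is a cscK variety in $S$.
Its Donaldson--Futaki invariant is a multiple of the weight on the CM
line~\cite{PRS}. This weight vanishes because of the invariant section
in Lemma~\ref{lem:cm}. If $X_x$ is K-polystable, the configuration is a
product, so $X_x$ is cscK. The converse is the theorem of Berman, Darvas,
and Lu~\cite[Theorem 1.6]{BDL}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moduli}]
Let $y,y'\in Z$ be cscK points. We first note that
\begin{equation}\label{eq:separated}
 x_j\to y,\quad g_jx_j\to y'\quad\Longrightarrow\quad y'\in Gy.
\end{equation}
Indeed, we can replace $x_j$ by sufficiently close points with smooth
fibres and apply Proposition~\ref{prop:two}. Thus the orbit closure of
each point of $Z^{\rm ss}$ contains exactly one cscK orbit.
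Let $\mathfrak M$ be the set of these orbits and
$\Pi:Z^{\rm ss}\to\mathfrak M$ the resulting map. Give $\mathfrak M$ the
quotient topology and the sheaf of $G$-invariant holomorphic functions.

Fix $y$, $S$, and $U$ as in Theorem~\ref{thm:local}. By
Neeman~\cite{Neeman}, $q$ is a topological quotient map, and the closed
orbits over points tending to $q(y)$ have representatives tending to $y$.
Hence $q^{-1}(O)\subset HU$ for some open neighborhood $O$ of $q(y)$.
By Theorem~\ref{thm:local}(iv), the \'etale map
$G\times_Hq^{-1}(O)\to Z$ is injective. It is therefore an isomorphism
onto an open set $Z_O$, and $Z_O\subset Z^{\rm ss}$ by (iii).
An invariant open set contains every orbit whose closure meets it.
Thus the sets $Z_O$ cover $Z^{\rm ss}$ and are saturated for $\Pi$.

By (ii) and (iii), the restriction of $\Pi$ to $Z_O$ is identified with
the map $G\times_Hq^{-1}(O)\to O$. Invariant holomorphic functions on
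$q^{-1}(O)$ are precisely the pullbacks of holomorphic functions on $O$,
by Snow~\cite{Snow}. Hence the sets $O$ are analytic charts for
$\mathfrak M$. If $\Pi(y)$ and $\Pi(y')$ have no disjoint neighborhoods,
there are cscK orbits with representatives tending to $y$ and to $y'$.
By \eqref{eq:separated}, $\Pi(y)=\Pi(y')$. Thus $\mathfrak M$ is
Hausdorff.
\end{proof}

\end{document}
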